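# On the Cauchy problem for quasi-linear backward stochastic PDEs and coupled forward–backward SDEs with random coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that coupled forward–backward stochastic differential equations (FBSDEs) with random coefficients are uniquely solvable on every time interval and in every dimension under super-parabolicity. No monotonicity, smallness or regularity in $(t,\omega)$ is assumed. The diffusion coefficients may depend on the backward state, and the generator may have triangular quadratic growth. This extends the theorem of Ma–Protter–Yong and Delarue to random coefficients. We also obtain global classical solutions, in the Hölder spaces of Tang and Wei, of quasi-linear systems of backward stochastic partial differential equations (BSPDEs).

*AMS subject classifications:* 60H15, 60H10, 35K59.

## 1. Introduction

We study the quasi-linear system of BSPDEs
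$$
\begin{cases}
-du=\big[a^{ij}(t,x,u)\,\partial^2_{ij}u+\sigma^{il}(t,x,u)\,\partial_iv_l+H(t,x,u,\nabla u,v)\big]dt-v_l\,dW^l_t,\\
u(T,x)=\Phi(x),\qquad x\in\mathbb R^n.
\end{cases}\tag{1.1}
$$
Here $u$ is $\mathbb R^m$-valued, $W$ is a $d$-dimensional Brownian motion, and repeated indices are summed. All coefficients are predictable functionals of $W$. The system is super-parabolic, that is, $2a=\sigma\sigma^*+\rho\rho^*$ with $\rho\rho^*$ uniformly positive. With a Brownian motion $B$ independent of $W$, its characteristics form the FBSDE
$$
\begin{cases}
dX_s=b(s,X_s,Y_s,Z_s,Q_s)\,ds+\sigma(s,X_s,Y_s)\,dW_s+\rho(s,X_s,Y_s)\,dB_s,\\
dY_s=-f(s,X_s,Y_s,Z_s,Q_s)\,ds+Z_s\,dW_s+Q_s\,dB_s,\\
X_t=\xi,\qquad Y_T=\Phi(X_T).
\end{cases}\tag{1.2}
$$
The two problems are linked by $Y_s=u(s,X_s)$ and
$$
H(t,x,y,p,v)=(f+p\,b)(t,x,y,v+p\sigma,p\rho).\tag{1.3}
$$
The question is whether they can be solved for arbitrary $T$.

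Lipschitz continuity alone gives solvability only for small $T$ (Antonelli [1]). For deterministic coefficients and nondegenerate diffusion, global solvability is due to Ma, Protter and Yong [20] and Delarue [5]. Bensoussan and Frehse [2], Xing and Žitković [29] and Jackson [13] treat Markovian systems of quadratic growth. These results rest on the regularity theory of deterministic parabolic systems.

Ma and Yong [23] proposed to reach random coefficients through BSPDEs. The global results we know of instead require monotonicity [11, 26], weak coupling [24], or structural conditions on the derivatives of the coefficients, mostly in dimension one [21, 22]. Non-Markovian quadratic systems have been solved under diagonal or triangular conditions on the dependence of the generator on the martingale integrand [12, 14].

On the analytic side, Tang and Wei [27] began the Hölder theory of BSPDEs, naming FBSDEs with random coefficients as a motivation. They treat scalar linear and semi-linear equations with deterministic $a$ and without the term $\sigma^{il}\partial_iv_l$. Li, Tang and Ye [18] recently proved Schauder estimates for general linear equations with random coefficients, and applied them to semi-linear Bellman equations. In both papers the spatial regularity of the leading coefficients is given in advance. In (1.1) it depends on that of the solution.

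Our main result, Theorem 4.6, is that (1.2) has a unique solution for every $T$, $n$ and $m$. Its Lipschitz case, Corollary 4.7, is Delarue's theorem with random coefficients. Its quadratic case gives Nash equilibria for games with random data and any number of players (Corollary 4.8). Theorem 5.3 gives the global classical solution of (1.1).

The two-noise setting goes back to Peng [25]. The condition on $\rho$ cannot be replaced by nondegeneracy of $(\sigma,\rho)$; see Remark 4.1. As in [5], the terminal function is bounded and the diffusion does not depend on $(Z,Q)$. Quadratic growth is allowed in $Q$, which corresponds to $\nabla u$, but not in $Z$.

The difficulty is that $u$ has no uniform modulus of continuity in time, even when it is independent of $x$. So its oscillation on small parabolic cylinders need not decay. We instead compare two solutions of (1.2) which share $W$ and have different $B$. Independent copies of $B$ give a Hölder estimate, and almost reflected copies improve it to a Lipschitz estimate.

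The first step needs the estimates of Krylov [16] and Krylov and Safonov [17] for target sets that depend on the driving noise $W$, and we prove these. Estimates of this kind were applied to deterministic systems in [4, 6, 13]. The Lyapunov function below is that of [2], and reflection coupling is due to Lindvall and Rogers [19].

Section 2 contains the assumptions and the local theory. Section 3 treats occupation times of random sets. Section 4 solves (1.2), and Section 5 solves (1.1).

## 2. Preliminaries

### 2.1. Notation and known results

Let $\Omega^0$ be the Wiener space of $W$, with augmented filtration $\mathbb F$ and predictable $\sigma$-algebra $\mathscr P$. A *basis* is a filtered probability space $(\Omega,\mathbb G,P)$, satisfying the usual conditions, on which $(W,B)$ is a $\mathbb G$-Brownian motion. We write $E_t$ and $P_t$ for conditioning on $\mathcal G_t$.

Matrices carry the Euclidean norm, $q^i$ is the $i$th row of $q$, and $\rho^+=\rho^*(\rho\rho^*)^{-1}$. Balls are denoted by $\mathbb B(x,r)$. For processes on a given time interval,
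$$
\|U\|_{\mathscr S^2}^2=E\sup_s|U_s|^2,\qquad \|V\|^2_{\mathscr L^2}=E\!\int|V_s|^2ds,\qquad \|\kappa\|^2_{BMO}=\sup_s\Big\|E_s\!\int_{r\ge s}|\kappa_r|^2dr\Big\|_\infty .
$$
As in [27], $C^{k+\alpha}(\mathbb R^n,\mathbf Y)$ is the Hölder space of functions with values in a Banach space $\mathbf Y$.

We use three known facts.

**(F1)** [15, Theorems 2.3 and 3.1]. If $\|\kappa\|_{BMO}\le K$ on $[t,T]$, the stochastic exponential of $\int_t^\cdot\kappa\,dB$ defines a probability $\widetilde P\sim P$. Moreover $\widetilde P_t(A)\le CP_t(A)^{c}$ for all events $A$, where $C,c>0$ depend only on $K$.

**(F2)** [7, Section 1]. With a universal constant $C$,
$$
\|\kappa U\|_{\mathscr L^2}\le C\|\kappa\|_{BMO}\|U\|_{\mathscr S^2},\qquad \Big\|\int|\kappa||V|\,ds\Big\|_{L^2}\le C\|\kappa\|_{BMO}\|V\|_{\mathscr L^2}.
$$

**(F3)** (Brenier, McCann; see [28, Theorems 2.12 and 4.8]). Let $\xi\in L^2$ have a positive density $\mu$ on $\mathbb R^N$. There is a convex Lipschitz function $\phi$, the *potential* of $\xi$, such that $\nabla\phi(\xi)$ is uniform on the centered ball of unit volume. It satisfies $\det\nabla^2\phi=\mu$ a.e. In particular, $\Delta\phi\ge N\mu^{1/N}$ as measures.

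### 2.2. Assumptions

The coefficients $b,\sigma,\rho,f$ are $\mathscr P\otimes$Borel measurable, and $\Phi$ is $\mathcal F_T\otimes$Borel measurable. For each $M>0$ there is a constant $\Lambda=\Lambda_M\ge1$ such that the first three assumptions hold whenever $|y|,|y'|\le M$. A prime on a coefficient means evaluation at $(t,x',y',z',q')$.

**Assumption 2.1** (Super-parabolicity). $\rho\rho^*\ge\Lambda^{-1}I$ and $|\sigma|+|\rho|\le\Lambda$.

**Assumption 2.2** (Boundedness and continuity). The functions $\Phi$, $b(t,x,y,0,0)$ and $f(t,x,y,0,0)$ are bounded by $\Lambda$. With $\varrho=|x-x'|+|y-y'|$ and $\kappa=1+|q|+|q'|$,
$$
\begin{aligned}
|\Phi-\Phi'|+|\sigma-\sigma'|+|\rho-\rho'|&\le\Lambda\varrho,\\
|b-b'|&\le\Lambda(\kappa\varrho+|z-z'|+|q-q'|),\\
|f-f'|&\le\Lambda(\kappa^2\varrho+|z-z'|+\kappa|q-q'|).
\end{aligned}
$$

**Assumption 2.3** (Triangular growth). For some $\beta\in[1,2)$,
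$$
|f^i(t,x,y,z,q)-f^i(t,x,y,z,0)|\le\Lambda\big(1+|q|^\beta+\mathcal T_i(q)\big),\qquad \mathcal T_i(q):=|q^i||q|+\sum_{j<i}|q^j|^2 .
$$

**Assumption 2.4** (Maximum principle). For some $K>0$, one of the following holds for all arguments:

(a) $\langle y,f\rangle\le K(1+|y|^2)+\frac12(|z|^2+|q|^2)$;

(b) $\langle e,f\rangle\le K(1+|e^*z|^2+|e^*q||q|)$ for every $e$ in a finite set which positively spans $\mathbb R^m$.

Assumptions 2.3 and 2.4(b) are modeled on the conditions of the Markovian theory [2, 29].

**Definition 2.1.** A *solution* of (1.2) on a basis, with $\xi\in L^2(\mathcal G_t)$, is an adapted process $\Theta=(X,Y,Z,Q)$ satisfying (1.2), with $Y$ bounded and $\int_t^T(|Z|^2+|Q|^2)ds<\infty$ a.s.

**Definition 2.2.** A *decoupling field* on $[t_0,T]$ is a bounded $\mathscr P\otimes$Borel function $u$, Lipschitz in $x$ uniformly in $(t,\omega)$, with the following property. On every basis, for all $t\ge t_0$ and $\xi\in L^2(\mathcal G_t)$, there is a solution with $Q$ bounded and $Y_s=u(s,X_s)$ a.s. for each $s$. We call it a *$u$-solution*.

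We identify fields which agree a.s. for each $(t,x)$.

### 2.3. Local solvability

**Lemma 2.1.** *Let $dX=b\,ds+\sigma\,dW+\rho\,dB$ and $dY=-f\,ds+Z\,dW+Q\,dB$, with processes $b,f,Z,Q\in\mathscr L^2$ and $|\sigma|+|\rho|\le\Lambda$. Suppose $Y_s=u(s,X_s)$, where $u$ is bounded, $\mathbb F$-adapted and $L$-Lipschitz in $x$. Then $|Q|\le\Lambda L$ a.e.*

*Proof.* The increment $B_{s+h}-B_s$ is independent of $\mathcal G_s\vee\mathcal F_T$. Hence
$$
E_s\!\int_s^{s+h}\!Q\,dr=E_s\Big[\Big(u(s+h,X_{s+h})-u(s+h,X_s)+\int_s^{s+h}\!f\,dr\Big)(B_{s+h}-B_s)^*\Big].
$$
By Bessel's inequality, the norm of this matrix is at most
$$
h\Lambda L+h(L+1)\Big(E_s\int_s^{s+h}(|b|^2+|f|^2)\,dr\Big)^{1/2}.
$$
Divide by $h$ and let $h\to0$. ∎

**Lemma 2.2.** *For $M,L\ge1$ there is $\delta>0$ such that every decoupling field on $[t_1,T]$ with bound $M$ and Lipschitz constant $L$ extends to $[(t_1-\delta)^+,T]$.*

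*Proof.* In the coefficients, project $y$ onto the ball of radius $M+1$ and $q$ onto the ball of radius $2L\Lambda_{M+1}$. They become globally Lipschitz. Impose $Y_{t_1}=u(t_1,X_{t_1})$, and work in the filtration generated by $\mathcal G_t$ and the later increments of $(W,B)$.

For $t_1-t\le\delta$ small, the usual contraction argument [5], [30, Section 8.2] gives a unique square-integrable solution. The conditional $\mathscr S^2\times\mathscr S^2\times\mathscr L^2\times\mathscr L^2$ distance between two solutions is at most $C|\xi-\xi'|$, with $C$ independent of $\delta$. Inserting this bound in the equations, and applying Itô's formula to $|Y|^2$, we get
$$
|Y_t-Y'_t|\le(L+C\sqrt\delta)|\xi-\xi'|,\qquad |Y_t|^2\le e^{C\delta}(M^2+C\delta).
$$

For $\xi=x$ the iteration uses only $W$ and the increments of $B$ after $t$. Thus $u(t,x):=Y_t$ is an $\mathcal F_t$-measurable functional, independent of the basis. For small $\delta$ it is $2L$-Lipschitz and bounded by $M+1$. Uniqueness and approximation by simple initial values give $Y_s=u(s,X_s)$.

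In particular, $u(\cdot,x)$ is adapted and right-continuous in $L^1$, so it has a predictable version. Choose these versions for rational $x$ and extend by continuity, setting $u=0$ where the bounds fail. By Lemma 2.1 the projections are inactive. Finally, continue each solution after $t_1$ by a $u$-solution. ∎

## 3. Occupation times of random sets

In this section $\Omega=\Omega^0\times\Omega^1$, the factor $\Omega^1$ carries an $N$-dimensional Brownian motion $B$, and $\mathbb G$ is the augmented filtration of $(W,B)$. Consider the $\mathbb R^N$-valued process
$$
X_t=x+\int_0^t\sigma_s\,dW_s+\int_0^t\rho_s\,dB_s,\qquad |\sigma|\le\Lambda,\quad \rho=\rho^*,\quad\Lambda^{-1}I\le\rho\le\Lambda I,\tag{3.1}
$$
where $\sigma$ and $\rho$ are $\mathbb G$-predictable. Constants depend only on $N$, $\Lambda$ and the indicated parameters.

Functions $F$ and sets $A$ are defined on $\Omega^0\times(0,1]\times\mathbb R^N$ and are $\mathscr P\otimes$Borel measurable. Their norms $\|F\|_p$ and measures $|A|$ refer to $dP\,dt\,dx$. Put
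$$
\nu(F)=E\int_0^1F(s,X_s)\,ds,\qquad\nu(A)=\nu(1_A).
$$

### 3.1. The upper bound

**Lemma 3.1.** *For $F\ge0$, we have $\nu(F)\le C\|F\|_{N+1}$.*

*Proof.* Enlarge $\Omega^1$ by an independent Gaussian vector $\zeta$ of covariance $\varepsilon I$ and an independent variable $\vartheta$ uniform on $[0,1]$. Write $E^0,E^1$ for integration over the two factors. For $\xi\in L^2(\Omega^1;\mathbb R^N)$ define
$$
\mathcal E(\xi)=\sup_U E^1\langle\xi,U\rangle,
$$
where $U$ ranges over the variables uniform on the centered ball of unit volume. This functional is convex and Lipschitz.

If $\xi$ has potential $\phi$, then
$$
\mathcal E(\xi)-\mathcal E(\xi')\ge E^1\phi(\xi)-E^1\phi(\xi')\qquad\text{for all }\xi'.\tag{3.2}
$$
Indeed, $\langle\xi',U\rangle\le\phi(\xi')+\phi^\star(U)$, where $\phi^\star$ is the Legendre transform, and equality holds for the pair $(\xi,\nabla\phi(\xi))$.

Let $t_i=ih$ be a uniform partition of $[0,1]$. For $s\in[t_i,t_{i+1}]$, average $X_s$ over the increments of $W$ after $t_i$. The result is
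$$
\bar X_s=X_{t_i}+\int_{t_i}^s\bar\rho_r\,dB_r .
$$
Here $\bar\rho$ is the corresponding average of $\rho$, so it is symmetric and $\bar\rho\ge\Lambda^{-1}I$. Jensen's inequality gives
$$
E^0\mathcal E(X_{t_{i+1}}+\zeta)\ge E^0\mathcal E(\bar X_{t_{i+1}}+\zeta).
$$

Fix $\omega^0$, so that $\bar X$ is a martingale on $\Omega^1$, and put $\xi=\bar X_{t_i+h\vartheta}+\zeta$. Potentials are convex, so (3.2) gives $\mathcal E(\bar X_{t_{i+1}}+\zeta)\ge\mathcal E(\xi)$.

Let $\phi$ be the potential of $\xi$, and let $p_s$ be the density of $\bar X_s+\zeta$. The density of $\xi$ is at least
$$
\mu_i:=h^{-2}\int_{t_i}^{t_{i+1}}(t_{i+1}-s)\,p_s\,ds.
$$
Apply Itô's formula to the smooth convex function $E^1\phi(\cdot+\zeta)$. With (3.2) and (F3), this yields
$$
\mathcal E(\xi)-\mathcal E(X_{t_i}+\zeta)\ge\frac h{2\Lambda^2}\int\mu_i\,d(\Delta\phi)\ge ch\int\mu_i^{1+1/N}dx .
$$
Combining the three inequalities and summing over $i$, we obtain
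$$
\sum_ihE^0\!\int\mu_i^{1+1/N}dx\le C\big(E^0\mathcal E(X_1+\zeta)-\mathcal E(x+\zeta)\big)\le C .
$$

Suppose $F$ is bounded, adapted, continuous in $(t,x)$ and supported in a fixed ball. By Hölder's inequality,
$$
\sum_i\int_{t_i}^{t_{i+1}}\frac{t_{i+1}-s}h\,EF(t_i,\bar X_s+\zeta)\,ds\le C\Big(\sum_ihE\!\int F(t_i,x)^{N+1}dx\Big)^{\frac1{N+1}}.
$$
Since $E|\bar X_s-X_{t_i}|^2\le Ch$, the left side tends to $\nu(F)/2$ as $h,\varepsilon\to0$. The right side tends to $C\|F\|_{N+1}$. Such functions are dense in $L^{N+1}(\nu+dP\,dt\,dx)$, which proves the lemma. ∎

### 3.2. The lower bound

A *parabolic cube* is a set $D=I_D\times J_D$, where $I_D=(t_D,t_D+r_D^2]$ and $J_D$ is a cube of side $r_D$ and center $x_D$. Given $A$, set
$$
m_D(s)=E\Big[\,r_D^{-N-2}\!\int_D1_A\,dt\,dx\ \Big|\ \mathcal F_s\Big].
$$
This martingale is continuous because $\mathbb F$ is Brownian.

**Lemma 3.2.** *There is $\delta\in(0,1)$, and for each $R>0$ there is $c_R>0$, such that the following holds. If $\tau$ is an $\mathbb F$-stopping time with values in $[t_D-16r_D^2,t_D]$, then*
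$$
E_\tau\int1_{A\cap D}(s,X_s)\,ds\ge c_Rr_D^2\quad\text{on }\{m_D(\tau)\ge1-\delta,\ |X_\tau-x_D|\le Rr_D\}.
$$

*Proof.* On this event, Markov's inequality shows that with conditional probability at least $1/2$,
$$
m_D(t_D)\ge1-4\delta\qquad\text{and}\qquad|X_{t_D}-x_D|\le(R+C)r_D .
$$
Freeze the paths up to $t_D$ and rescale. We may then assume $t_D=0$, $r_D=1$, $x_D=0$, $|x|\le R+C$ and $|D\setminus A|\le4\delta$.

For $\varepsilon\in(0,1/2)$, let $\widetilde P$ be the Girsanov measure under which $W$ and
$$
\widetilde B=B+\varepsilon^{-1}\int_0^{\cdot\wedge\varepsilon}\rho_s^{-1}x\,ds
$$
form a Brownian motion. For $s\ge\varepsilon$ we have $X_s=\int_0^s\sigma\,dW+\int_0^s\rho\,d\widetilde B$. Fix $\varepsilon=\varepsilon(N,\Lambda)$ such that $\widetilde P(X_s\in J_D)\ge1/2$ for $s\in[\varepsilon,2\varepsilon]$.

The density of $\widetilde P$ is $\mathcal G_\varepsilon$-measurable, and the law of $W$ is unchanged. So Lemma 3.1, applied conditionally on $\mathcal G_\varepsilon$, and Jensen's inequality give
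$$
\widetilde E\int_\varepsilon^11_{D\setminus A}(s,X_s)\,ds\le C(4\delta)^{1/(N+1)}\le\varepsilon/4,
$$
for a $\delta$ which does not depend on $R$. The variable $S=\int1_{A\cap D}(s,X_s)ds\in[0,1]$ therefore satisfies
$$
(\varepsilon/4)^2\le(\widetilde ES)^2\le E\big[(d\widetilde P/dP)^2\big]\,ES^2\le C_R\,ES.\qquad∎
$$

**Proposition 3.3.** *Let $D_0=(0,1]\times[-\frac12,\frac12)^N$. For each $\theta>0$ there is $c(\theta)>0$ such that $\nu(A)\ge c(\theta)$ whenever $|x|\le1$, $A\subset\Omega^0\times D_0$ and $|A|\ge\theta$.*

*Proof.* **Step 1. Selection of cubes.** Subdivide $D_0$ repeatedly, splitting each cube into $2^{N+2}$ parabolic cubes of half the side. Write $\hat D$ for the parent of $D$, and put $t_{\hat D_0}=0$. Define
$$
\tau_D=\inf\{s\in[t_{\hat D},t_D]:\ m_{D'}(s)\ge1-\delta\text{ for some child }D'\text{ of }D\},
$$
with $\inf\emptyset=\infty$. If $\tau_{D_0}=0$, Lemma 3.2 gives $\nu(A)\ge c$. Assume henceforth that $\tau_{D_0}=\infty$.

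Let $F_D$ be the event that $\tau_D$ is finite while the times of all ancestors of $D$ are infinite. Then $F_D\in\mathcal F_{\tau_D\wedge t_D}$. The sets $F_D\times D$ are predictable and disjoint. Let $A^*$ be their union.

On $F_D$ we have $m_D(\tau_D)\le1-\delta$. If $\tau_D=t_{\hat D}$, this follows from $\tau_{\hat D}=\infty$. Otherwise continuity gives $m_{D'}(\tau_D)\le1-\delta$ for every child $D'$, and $m_D$ is the average of the $m_{D'}$.

Let $\mathscr H_k$ be generated by the sets $F\times D$, with $D$ of generation $k$ and $F\in\mathcal F_{t_{\hat D}}$. These $\sigma$-algebras increase and generate $\mathscr P\otimes$Borel on $\Omega^0\times D_0$. The conditional expectation of $1_A$ given $\mathscr H_k$ equals $m_D(t_{\hat D})$ on $D$. By martingale convergence it tends to $1$ a.e. on $A$. So $A\subset A^*$ up to a null set, and
$$
|A|=\sum_Dr_D^{N+2}E[1_{F_D}m_D(\tau_D)]\le(1-\delta)|A^*|.\tag{3.3}
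$$

**Step 2. Comparison of occupation times.** We claim that for all large $R$,
$$
\nu(A^*)\le C_R\,\nu(A)+C/R.\tag{3.4}
$$
Work on $F_D$. Write $\tau=\tau_D$, $r=r_D$ and $S_D=\int1_D(s,X_s)ds\le r^2$.

If $|X_\tau-x_D|\le Rr$, Lemma 3.2 applied to a child of $D$ gives
$$
E_\tau S_D\le C_R\,E_\tau\int1_{A\cap D}(s,X_s)\,ds .
$$

Otherwise $lr<|X_\tau-x_D|\le2lr$ for some $l\in\{R,2R,4R,\dots\}$. By the Burkholder–Davis–Gundy inequality, the conditional probability that $X$ moves by $lr/2$ within time $5r^2$ is at most $Cl^{-N-1}\le1/2$. If it does not, it avoids $J_D$ and stays in $\mathbb B(x_D,3lr)$. Hence
$$
E_\tau S_D\le Cl^{-N-1}E_\tau\int_{I_D}1_{\mathbb B(x_D,3lr)}(X_s)\,ds.
$$

Summing over $D$, we get
$$
\nu(A^*)\le C_R\,\nu(A)+C\sum_ll^{-N-1}\nu(g_l),\qquad g_l:=\sum_D1_{F_D\times I_D\times\mathbb B(x_D,3lr_D)} .
$$
For fixed $(\omega,t)$, the cubes $J_D$ that occur in $g_l$ are disjoint subsets of the unit cube. We use the duality argument of [3]. If $\psi\ge0$ and $\mathcal M$ is the uncentered maximal operator, then
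$$
\int g_l\psi\,dx\le Cl^N\sum\int_{J_D}\mathcal M\psi\,dx\le Cl^N\|\psi\|_{L^{1+1/N}(\mathbb R^N)}.
$$
Thus $\|g_l\|_{N+1}\le Cl^N$. Lemma 3.1 now gives (3.4).

**Step 3. Iteration.** Suppose the proposition holds for $\theta/(1-\delta)$ with constant $c'$. Take $R$ with $C/R\le c'/2$. Then (3.3) and (3.4) prove it for $\theta$. It is vacuous for $\theta>1$, so it holds for all $\theta>0$. ∎

## 4. FBSDEs with random coefficients

Assumptions 2.1–2.4 hold throughout this section.

### 4.1. Energy estimates

**Lemma 4.1.** *Every decoupling field is bounded by a constant $M_0$ which depends only on $T$, $\sup|\Phi|$ and the data in Assumption 2.4.*

*Proof.* Consider a $u$-solution. In case (a), the process $e^{2Ks}(1+|Y_s|^2)$ is a submartingale.

In case (b), write $K|e^*Q||Q|=e^*Q\,\vartheta$ with $\vartheta$ bounded. Under the measure for which $B-\int\vartheta\,ds$ is Brownian, $\exp(2K\langle e,Y_s\rangle+2K^2s)$ is a submartingale. Hence $\langle e,Y_t\rangle\le|e|\sup|\Phi|+KT$ for each $e$ in the positively spanning set. ∎

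Now fix $M$ and $\Lambda=\Lambda_M$. Constants may depend on $M,\Lambda,\beta,T$ and the dimensions. For a matrix $\zeta$ with $m$ rows, put
$$
\mathcal Lh=\tfrac12\partial^2_{ij}h\,\langle\zeta^i,\zeta^j\rangle-2\Lambda\sum_i|\partial_ih|\,\mathcal T_i(\zeta).
$$

**Lemma 4.2** (cf. [2, 29]). *There is a smooth function $h$ such that $c|y|^2\le h(y)\le C|y|^2$ and $\mathcal Lh\ge|\zeta|^2$ for $|y|\le2M$.*

*Proof.* The operator $\mathcal L$ is superadditive, and $\mathcal L(e^g)=e^g(\mathcal Lg+\frac12|\nabla g\,\zeta|^2)$. Starting from $h_{m+1}=0$, we construct $h_k$ comparable to $\sum_{j\ge k}|y^j|^2$ such that
$$
\mathcal Lh_k\ge\sum_{j\ge k}|\zeta^j|^2-C\sum_{j<k}|\zeta^j|^2 .
$$
Then $h=h_1$ has the required properties.

Let $\zeta_-,\zeta_0,\zeta_+$ be the norms of the groups of rows with $j<k$, $j=k$ and $j>k$. Put $\lambda=4\Lambda^2+2$ and $g=e^{\lambda h_{k+1}}-1$. The induction hypothesis and Young's inequality give
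$$
\mathcal Lg-2\Lambda|\nabla g\,\zeta|\zeta_+\ge\tfrac\lambda2\zeta_+^2-C_1(\zeta_0^2+\zeta_-^2).
$$
Let $\phi=\cosh(\mu y^k)-1$ and $w=|\nabla(\phi+g)\zeta|$. We have $\mathcal T_k\le\zeta_0\zeta_++2\zeta_0^2+2\zeta_-^2$ and $|\phi'|\zeta_0\le w+|\nabla g\,\zeta|$. Therefore
$$
\mathcal L\phi\ge\big(\tfrac12\phi''-4\Lambda|\phi'|\big)\zeta_0^2-2\Lambda\big(w+|\nabla g\,\zeta|\big)\zeta_+-C\zeta_-^2 .
$$
Choose $\mu$ with $\mu^2/2-4\Lambda\mu\ge C_1+1$. Since $2\Lambda w\zeta_+\le\frac12w^2+2\Lambda^2\zeta_+^2$, adding the two estimates gives
$$
\mathcal L(\phi+g)+\tfrac12w^2\ge\zeta_0^2+\zeta_+^2-C\zeta_-^2 .
$$
Take $h_k=e^{\phi+g}-1$. ∎

**Lemma 4.3.** *Every solution with $|Y|\le M$ satisfies*
$$
\|(Z,Q)\|_{BMO}\le C,\qquad E_t\sup_{t\le s\le (t+r^2)\wedge T}|X_s-X_t|^2\le Cr^2.\tag{4.1}
$$
*Let $\Theta,\Theta'$ be two such solutions, driven by $(W,B)$ and $(W,B')$, where $(W,B,B')$ is a Brownian motion. Then for stopping times $\tau\in[t,T]$,*
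$$
h(Y_t-Y'_t)+\tfrac12E_t\!\int_t^\tau|Q|^2ds\le E_t\Big[h(Y_\tau-Y'_\tau)+C\!\int_t^\tau(1+|X-X'|)\,ds\Big].\tag{4.2}
$$

*Proof.* With $\zeta=(Z,Q)$, we have $|f^i|\le C(1+|\zeta|^\beta)+\Lambda\mathcal T_i(\zeta)$. By Lemma 4.2, the drift of $h(Y)$ is at least $\frac12|\zeta|^2-C$. Localization gives the BMO bound. The bound on $X$ follows because $|b|\le C(1+|\zeta|)$.

The process $Y-Y'$ has integrand $\zeta=(Z-Z',Q,-Q')$. Passing through the values of $f$ at $q=0$, we find
$$
|f^i-f'^i|\le C(1+|X-X'|+|\zeta|^\beta)+2\Lambda\mathcal T_i(\zeta).
$$
Itô's formula for $h(Y-Y')$ gives (4.2). ∎

### 4.2. Hölder and Lipschitz estimates

Let $u$ be a decoupling field on $[t_0,T]$, and take $M=M_0$. The constants below depend neither on $t_0$ nor on the Lipschitz constant of $u$.

An a.s. inequality between $(X_s,Y_s)$ and $(X'_s,Y'_s)$ at each fixed time extends to stopping times by continuity. We use this without further comment.

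**Proposition 4.4.** *There are $C$ and $\gamma\in(0,1)$ such that $|u(t,x)-u(t,x')|\le C|x-x'|^\gamma$.*

*Proof.* Define
$$
k(r)=\sup_t\ \operatorname*{ess\,sup}_\omega\ \sup_{|x-x'|\le r}h\big(u(t,x)-u(t,x')\big).
$$
It suffices to find $R>1$ and $c>0$ such that
$$
k(r)\le(1-c)k(Rr)+Cr^2,\qquad r\le1/R.\tag{4.3}
$$
Indeed, iteration then gives $k(r)\le Cr^{2\gamma}$.

Let $|x-x'|\le r$. Let $\Theta,\Theta'$ be $u$-solutions from $(t,x)$ and $(t,x')$, driven by $(W,B)$ and $(W,B')$ with $B'$ independent. If $T-t\le r^2$, then (4.1), (4.2) and the Lipschitz bound on $\Phi$ give $h(Y_t-Y_t')\le Cr^2$. So assume $T-t>r^2$.

Let $J$ be the cube of side $r$ centered at $x$, and let $R\ge\sqrt n$. Put
$$
A=\big\{(\omega,s,\eta,\eta')\in\Omega^0\times(t,t+r^2]\times J\times J:\ h\big(u(s,\eta)-u(s,\eta')\big)\le\tfrac12k(Rr)\big\}.
$$
For each $s$, almost surely, $u(s,J)$ has diameter at most $Ck(Rr)^{1/2}$. It can therefore be split into $K_0$ pieces within which $h(y-y')\le\frac12k(Rr)$. The number $K_0$ depends only on $m$ and the constants of Lemma 4.2. By the Cauchy–Schwarz inequality, the $(\omega,s)$-section of $A$ has measure at least $r^{2n}/K_0$.

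Remove the drifts of $X$ and $X'$ on $[t,T]$ by a Girsanov transformation of $(B,B')$, with kernel $-(\rho^+b,\rho'^+b')$. Its BMO norm is bounded by (4.1). Denote the new measure by $\widetilde P$, and the new Brownian motion by $(W,\widetilde B,\widetilde B')$.

Set $d\hat B=(\rho\rho^*)^{-1/2}\rho\,d\widetilde B$, and define $\hat B'$ likewise. By Lévy's theorem, $(W,\hat B,\hat B')$ is a $\widetilde P$-Brownian motion. The process $X$ solves a driftless SDE, driven by $(W,\hat B)$, with coefficients $\sigma(s,\cdot,u(s,\cdot))$ and $(\rho\rho^*)^{1/2}(s,\cdot,u(s,\cdot))$. The same holds for $X'$ with $(W,\hat B')$. These coefficients are Lipschitz, so both processes are strong solutions.

Thus, conditionally on $\mathcal G_t$ and after rescaling, $(X,X')$ has the form (3.1) with $N=2n$. Proposition 3.3 gives $c_0>0$, independent of $R$, such that
$$
\widetilde P_t\big(h(Y_s-Y'_s)\le\tfrac12k(Rr)\text{ for some }s\in[t,t+r^2]\big)\ge2c_0 .
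$$
By Doob's inequality, we can fix $R$ such that $\widetilde P_t(\sup_{[t,t+r^2]}|X-X'|\ge Rr)\le c_0$.

Let $\tau$ be the first time that $h(Y-Y')\le\frac12k(Rr)$ or $|X-X'|=Rr$, capped at $t+r^2$. Then $h(Y_\tau-Y'_\tau)\le k(Rr)$ always. It is at most $\frac12k(Rr)$ with $\widetilde P_t$-probability at least $c_0$. By (F1), the same event has $P_t$-probability at least some $c_1>0$. Now (4.2) gives (4.3) with $c=c_1/2$. ∎

**Proposition 4.5.** *There is $C$ such that $|u(t,x)-u(t,x')|\le C|x-x'|$.*

*Proof.* Define
$$
\ell(r)=\Lambda\vee\sup_t\ \operatorname*{ess\,sup}_\omega\ \sup_{|x-x'|=r}\frac{|u(t,x)-u(t,x')|}r,\qquad L=\sup_{r>0}\ell(r)<\infty .
$$
We shall prove that, for $r$ below a threshold depending only on the data,
$$
\ell(r)\le\ell(2r)+CLr^{\gamma/3}.\tag{4.4}
$$
Summing over dyadic scales then gives $L\le\Lambda+2M/r_0+CLr_0^{\gamma/3}$ for every small $r_0$. Choosing $r_0$ with $Cr_0^{\gamma/3}\le1/2$ proves the proposition.

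**Step 1. The coupling.** Let $x-x'=re$ with $|e|=1$, and put $\varepsilon=r^{\gamma/3}$. Let $\Theta$ be a $u$-solution from $(t,x)$. Write $\rho_s=\rho(s,X_s,Y_s)$ and
$$
\mathbf n_s=\rho_s^+e/|\rho_s^+e|,\qquad O_s=I-2\mathbf n_s\mathbf n_s^*.
$$
With a further independent Brownian motion $B''$, let $B'=B$ up to time $t$, and afterwards
$$
dB'=\sqrt{1-\varepsilon^2}\,O\,dB+\varepsilon\,dB''.
$$
Then $(W,B')$ is a Brownian motion. Let $\Theta'$ be a $u$-solution from $(t,x')$ driven by it. Put
$$
S=r+2\int_t^\cdot|\rho^+e|^{-1}\mathbf n^*dB,\qquad \Xi=X-X'-Se .
$$
Since $\rho(I-O)\,dB=e\,dS$, we have $\Xi_t=0$ and
$$
d\Xi=(b-b')\,ds+(\sigma-\sigma')\,dW+(\rho-\rho')\,dB'+\rho\,(O\,dB-dB').\tag{4.5}
$$

Let $\tau$ be the first time that $S\in\{0,2r\}$ or $|\Xi|=r$, capped at $T$. Since $d\langle S\rangle\ge4\Lambda^{-1}ds$, we have $E_t(\tau-t)\le Cr^2$. On $[t,\tau]$, Proposition 4.4 gives
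$$
|X-X'|\le3r,\qquad|Y-Y'|\le\eta:=\min(C\varepsilon^3,3Lr).
$$

**Step 2. The errors.** Put $V=|Z-Z'|^2+|Q|^2+|Q'|^2$. On $[t,\tau]$,
$$
|f-f'|\le C(1+V),\qquad|b-b'|\le C(1+V^{1/2}).
$$
The quadratic variation of $Y-Y'$ has rate
$$
V-2\sqrt{1-\varepsilon^2}\,\langle Q,Q'O\rangle\ge\tfrac12\varepsilon^2V.
$$
Itô's formula for $|Y-Y'|^2$ therefore gives
$$
\tfrac12\varepsilon^2E_t\!\int_t^\tau V\,ds\le\eta^2+C\eta\,E_t\!\int_t^\tau(1+V)\,ds.
$$
For small $r$, the term with $V$ on the right is absorbed, because $\eta\le C\varepsilon^3$. Using also $r\le\varepsilon^3$, we obtain
$$
E_t\!\int_t^\tau V\,ds\le C\varepsilon^{-2}(\eta^2+r^2)\le C\min(\varepsilon^4,\varepsilon Lr).
$$
The martingale coefficients in (4.5) are bounded by $C\varepsilon$ on $[t,\tau]$. Consequently,
$$
E_t|\Xi_\tau|\le C\varepsilon r,\qquad E_t\!\int_t^\tau|f-f'|\,ds\le C\varepsilon Lr.\tag{4.6}
$$

**Step 3. Conclusion.** We claim that
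$$
|Y_\tau-Y'_\tau|\le\ell(2r)S_\tau+3L|\Xi_\tau| .
$$
If $S_\tau=0$ or $|\Xi_\tau|=r$, use the Lipschitz bound $L$. If $S_\tau=2r$, compare with $u(\tau,X'_\tau+2re)$. If $\tau=T$, use the Lipschitz bound $\Lambda\le\ell(2r)$ of $\Phi$.

Since $E_tS_\tau=r$, the backward equations and (4.6) give
$$
|Y_t-Y_t'|\le r\,\ell(2r)+C\varepsilon Lr .
$$
This proves (4.4). ∎

### 4.3. Existence and uniqueness

**Theorem 4.6.** *Let Assumptions 2.1–2.4 hold, and let $T>0$ be arbitrary. Then there is a decoupling field $u$ on $[0,T]$. On every basis, for all $t$ and $\xi\in L^2(\mathcal G_t)$, the FBSDE (1.2) has exactly one solution. It satisfies $Y_s=u(s,X_s)$ and*
$$
|u|+|\nabla u|+|Q|+\|Z\|_{BMO}\le C,
$$
*where $C$ depends only on $T$, the dimensions and the constants in the assumptions.*

*Proof.* **Existence.** Start from $u(T,\cdot)=\Phi$ and apply Lemma 2.2 repeatedly. By Lemma 4.1 and Proposition 4.5, the same $\delta$ serves at every step. The bounds on $Q$ and $Z$ come from Lemmas 2.1 and 4.3.

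**Uniqueness.** Let $M$ bound $u$ and the solutions under consideration. Suppose a solution $\Theta$ satisfies $Y_{t_1}=u(t_1,X_{t_1})$, and let $t_2=(t_1-\delta)\vee t$.

For $s\in[t_2,t_1]$, enlarge the basis by an independent $B'$. Let $\Theta'$ be a $u$-solution from $(s,X_s)$ driven by $(W,B')$. Then (4.1) and (4.2) give
$$
E_s\int_s^{t_1}|Q|^2dr\le C\,E_s|X_{t_1}-X'_{t_1}|^2+C\delta\le C\delta.
$$

Let $\hat\Theta$ be another solution, driven by $(W,B)$, with the same relation at $t_1$ and with $\hat X_{t_2}=X_{t_2}$. By the last estimate, $\kappa=1+|Q|+|\hat Q|$ has BMO norm at most $C\sqrt\delta$ on $[t_2,t_1]$.

Let $\mathcal N$ be the norm of $\Theta-\hat\Theta$ in $\mathscr S^2\times\mathscr S^2\times\mathscr L^2\times\mathscr L^2$ on this interval. It is finite by (4.1). Assumption 2.2 and (F2) yield
$$
\Big\|\int_{t_2}^{t_1}\big(|b-\hat b|+|f-\hat f|\big)ds\Big\|_{L^2}\le C\sqrt\delta\,\mathcal N .
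$$
The forward equation gives $\|X-\hat X\|_{\mathscr S^2}\le C\sqrt\delta\,\mathcal N$. Since $u(t_1,\cdot)$ is Lipschitz, the backward equation then gives $\mathcal N\le C\sqrt\delta\,\mathcal N$. Hence $\mathcal N=0$ for a small $\delta$ independent of $t_1$.

Taking for $\hat\Theta$ a $u$-solution shows that $Y_{t_2}=u(t_2,X_{t_2})$. By backward induction from $T$, every solution satisfies this relation at all points of a grid of mesh $\delta$. By forward induction, two solutions with the same initial value coincide. ∎

**Corollary 4.7.** *Suppose that $b,\sigma,\rho,f,\Phi$ are Lipschitz in $(x,y,z,q)$ uniformly in $(t,\omega)$, and bounded at $(y,z,q)=0$. Suppose also that $\rho\rho^*\ge\lambda I$ for some $\lambda>0$. Then, for every $T$, the FBSDE (1.2) has a unique solution in $\mathscr S^2\times\mathscr S^2\times\mathscr L^2\times\mathscr L^2$.*

*Proof.* Assumptions 2.1–2.3 and 2.4(a) hold. The first argument of Lemma 4.1 shows that $Y$ is bounded for every square-integrable solution. ∎

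**Remark 4.1.** Nondegeneracy of $(\sigma,\rho)$ is not enough. Take $b=y$, $\sigma=1$, $\rho=f=0$, $X_0=0$ and $\Phi(x)=\sin(x-W_T)$. Each root of $y=\sin(Ty)$ gives a solution with $Y\equiv y$. There are at least three roots when $T>1$.

We apply the quadratic case to a game with $m$ players. Let $\sigma,\rho$ be independent of $y$, and let $dX=\sigma\,dW+\rho\,dB$ with $X_0=x$. Player $i$ chooses a bounded predictable $\mathbb R^n$-valued process $\alpha^i$. Let $P^\alpha$ be the Girsanov measure with kernel $\rho^+\sum_j\alpha^j$ in $B$, under which $X$ has drift $\sum_j\alpha^j$. The costs are
$$
J^i(\alpha)=E^\alpha\Big[\Phi^i(X_T)+\int_0^T\big(c^i(s,X_s)+\tfrac12|\alpha^i_s|^2\big)ds\Big].
$$

**Corollary 4.8.** *Suppose $\sigma,\rho,\Phi$ satisfy Assumptions 2.1 and 2.2. Suppose the $\mathbb F$-predictable fields $c^i$ are bounded and uniformly Lipschitz in $x$. Then the game has a Nash equilibrium.*

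*Proof.* Put $p^i=q^i\rho^+$, $b=0$ and
$$
f^i=c^i+\tfrac12|p^i|^2-\Big\langle p^i,\sum_jp^j\Big\rangle .
$$
Assumptions 2.2, 2.3 and 2.4(b) hold, the last with the signed coordinate vectors. Theorem 4.6 provides a solution, and the processes $\bar\alpha^j=-(Q^j\rho^+)^*$ are bounded. If $\alpha^j=\bar\alpha^j$ for $j\ne i$, the equation for $Y^i$ gives
$$
J^i(\alpha)=EY^i_0+\tfrac12E^\alpha\int_0^T|\alpha^i-\bar\alpha^i|^2ds .
$$
So $\bar\alpha$ is an equilibrium. ∎

## 5. Quasi-linear BSPDEs

Let $\varpi(x)=(1+|x|^2)^{-n}$. A solution $(w,\psi)$ of a BSPDE is *strong* if $\varpi w\in\mathscr L^2(H^2)$, $\varpi\psi\in\mathscr L^2(H^1)$, and the equation holds in $L^2_{loc}$.

We use the following result of Du and Meng [9], applied after multiplication by $\varpi$. Consider a linear super-parabolic BSPDE with bounded coefficients, the leading ones being Lipschitz in $x$. Suppose $\varpi$ times the free term lies in $\mathscr L^2(L^2)$, and $\varpi\Phi\in L^2(\Omega;H^1)$. Then there is a unique strong solution. Its norm, and $\sup_tE\|\varpi w(t)\|^2_{H^1}$, are controlled by the data. The solution is smooth in $x$ when the coefficients and data are.

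Let $\tilde\sigma(t,x)$ and $\tilde\rho(t,x)$ be $\mathbb F$-predictable, uniformly Lipschitz in $x$, and satisfy Assumption 2.1. Put $2\tilde a=\tilde\sigma\tilde\sigma^*+\tilde\rho\tilde\rho^*$. Let $G(t,x,z,q)$ be $\mathbb F$-predictable, uniformly Lipschitz in $(x,z,q)$, and bounded at $(z,q)=0$. With $\Phi$ bounded and Lipschitz, consider
$$
-dw=\big[\tilde a^{ij}\partial^2_{ij}w+\tilde\sigma^{il}\partial_i\psi_l+G(t,x,\psi+\nabla w\,\tilde\sigma,\nabla w\,\tilde\rho)\big]dt-\psi\,dW,\qquad w(T)=\Phi.\tag{5.1}
$$
Let $\bar X^{t,x}$ solve $d\bar X=\tilde\sigma\,dW+\tilde\rho\,dB$ from $(t,x)$. Let $\bar Y^{t,x}$ solve the BSDE with generator $G(s,\bar X_s,\cdot,\cdot)$ and terminal value $\Phi(\bar X_T)$.

**Lemma 5.1.** *Equation (5.1) has a unique strong solution, and $w(t,x)=\bar Y_t^{t,x}$ for each $t$ and a.e. $(\omega,x)$.*

*Proof.* The linear theory and a contraction in the energy norm of $(w,\nabla w,\psi)$, weighted by $e^{\lambda t}$ with $\lambda$ large, give existence and uniqueness. They also give stability with respect to $G$. The BSDE is stable too. By truncating the values of $G$, we may therefore assume that $G$ is bounded.

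For $0\le\chi\in C_c^\infty$ and predictable $\phi\ge0$, we have
$$
\int\chi(x)\,E\!\int_t^T\phi(s,\bar X^{t,x}_s)\,ds\,dx\le C_\chi\|\varpi\phi\|_{\mathscr L^2(L^2)}.\tag{5.2}
$$
Suppose first that the coefficients are smooth and $\phi$ is smooth with compact support. By the Itô–Wentzell formula, the left side is $E\int\chi\,w^\phi(t)\,dx$, where $w^\phi$ solves the linear equation with free term $\phi$ and zero terminal value. The constant in its estimate depends only on the Lipschitz bounds and $\Lambda$. Mollification of the coefficients and density in $\phi$ give the general case.

Put $\zeta=(\psi+\nabla w\,\tilde\sigma,\nabla w\,\tilde\rho)$ and $F=G(\cdot,\cdot,\zeta)$. Mollify $(w,\psi)$ in $x$ and apply the Itô–Wentzell formula:
$$
w_\varepsilon(t,x)+\int_t^T\zeta_\varepsilon(s,\bar X_s)\,d(W,B)=\Phi_\varepsilon(\bar X_T)+\int_t^TF_\varepsilon(s,\bar X_s)\,ds .
$$
Here $\varpi(F_\varepsilon-F)$ and $\varpi(\zeta_\varepsilon-\zeta)$ tend to $0$ in $\mathscr L^2(L^2)$. The stochastic integrals are martingales, because
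$$
|\zeta_\varepsilon(s,x)|\le C_\varepsilon\varpi(x)^{-1}\|\varpi(w,\psi)(s)\|_{L^2}.
$$

By (5.2), along a subsequence and for a.e. $x$, the right side converges in $L^1$ to the bounded variable $\Phi(\bar X_T)+\int_t^TF(s,\bar X_s)ds$. So the integrands converge in measure to the integrand of its martingale. By (5.2) again, that integrand is $\zeta(s,\bar X_s)$. We have thus obtained a square-integrable solution of the BSDE with initial value $w(t,x)$. ∎

**Lemma 5.2.** *Let $\alpha\in(0,1)$. If moreover $w$ and $\nabla w$ are bounded and $\Phi\in C^{1+\alpha}(\mathbb R^n,L^2(\Omega))$, then $w\in C^{2+\alpha}(\mathbb R^n,\mathscr L^2)$ and $\psi\in C^{1+\alpha}(\mathbb R^n,\mathscr L^2)$.*

*Proof.* We use Campanato's method for $\mathscr L^2$-valued functions. Related integral estimates were used for forward equations in [8].

Write $\|\cdot\|$ for the norm of $\mathscr L^2$, and put $U=(\nabla^2w,\nabla\psi)$. Translating the weight shows that the integrals of $\|U\|^2+\|\psi\|^2$ over unit balls are uniformly bounded. Fix $x_0$ and $r\le1$, and write $\mathbb B_r=\mathbb B(x_0,r)$. Let $g(r)$ and $o(r)$ be the root mean squares over $\mathbb B_r$ of $\|U\|$ and $\|U-U_{\mathbb B_r}\|$, where $U_{\mathbb B_r}$ is the average of $U$.

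Freeze $\tilde a$ and $\tilde\sigma$ at $x_0$, and collect the remaining terms in a free term $F$. The spatial gradient of the term $G$ in (5.1) is bounded by $C(1+|U|)$. The Lipschitz bounds and Poincaré's inequality therefore give
$$
\int_{\mathbb B_r}\|F-F_{\mathbb B_r}\|^2dx\le Cr^{n+2}\big(1+g(r)^2\big).
$$

Let $(w_2,\psi_2)$ solve the frozen equation on $\mathbb R^n$ with free term $1_{\mathbb B_r}(F-F_{\mathbb B_r})$. Its terminal value is $\Phi$ minus its first-order Taylor polynomial at $x_0$, cut off between $\mathbb B_r$ and $\mathbb B_{2r}$. The form
$$
2\langle\tilde a\xi,\xi\rangle+2\langle\tilde\sigma^*\xi,\eta\rangle+|\eta|^2=|\tilde\rho^*\xi|^2+|\tilde\sigma^*\xi+\eta|^2
$$
is coercive. Hence Itô's formula for $\int|\nabla w_2|^2$ gives, for $U_2=(\nabla^2w_2,\nabla\psi_2)$,
$$
\int\|U_2\|^2dx\le Cr^n\big(r\,g(r)+r^\alpha\big)^2 .\tag{5.3}
$$

Put $U_1=U-U_2$. The pair $(\mathsf w,\mathsf v)=\nabla^2(w-w_2,\psi-\psi_2)$ solves the frozen equation in $\mathbb B_r$ with zero free term and zero terminal value. The coefficients are constant in $x$, so mollification justifies the following computation.

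Let $\chi$ be a cutoff for $\mathbb B_{r/2}$ in $\mathbb B_r$. As in [10], let bars denote averages with weight $\chi^2$. Itô's formula for $\int\chi^2|\mathsf w-\bar{\mathsf w}|^2$ and coercivity yield
$$
\int\chi^2\big(\|\nabla\mathsf w\|^2+\|\mathsf v-\bar{\mathsf v}\|^2\big)\le C\int|\nabla\chi|^2\|\mathsf w-\bar{\mathsf w}\|^2 .
$$
An integration by parts gives $\|\bar{\mathsf v}\|\le Cr^{-1}o_1(r)$, where $o_1$ is the oscillation $o$ formed with $U_1$. The same energy inequality holds without the averages for all derivatives of $(\mathsf w,\mathsf v)$. Since $\nabla U_1=(\nabla\mathsf w,\mathsf v)$, Sobolev's inequality gives
$$
\sup_{\mathbb B_{r/4}}\|\nabla U_1\|\le Cr^{-1}o_1(r).
$$

Together with (5.3), this shows that for $\theta\le1/4$,
$$
o(\theta r)\le C_1\theta\,o(r)+C_\theta\big(r\,g(r)+r^\alpha\big),\qquad g(\theta r)\le g(r)+\theta^{-n/2}o(r).
$$
Fix $\theta$ with $C_1\theta\le\theta^\alpha/2$. For a small $c>0$, the quantity $S(r)=\max\{c\,r^{-\alpha}o(r),\,1+g(r)\}$ satisfies $S(\theta r)\le(1+Cr^\alpha)S(r)$. It is therefore bounded, uniformly in $x_0$. Campanato's criterion gives $U\in C^\alpha(\mathbb R^n,\mathscr L^2)$. ∎

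Following [27], we call $(u,v)$ a *classical solution* of (1.1) if
$$
(u,v)\in\big(C^\alpha(\mathbb R^n,\mathscr S^2)\cap C^{2+\alpha}(\mathbb R^n,\mathscr L^2)\big)\times C^{1+\alpha}(\mathbb R^n,\mathscr L^2)
$$
and the integral form of (1.1) holds for every $x$.

**Theorem 5.3.** *Let Assumptions 2.1–2.4 hold, and suppose $|b|\le\Lambda_M(1+|q|)$ for $|y|\le M$. Let $H$ be given by (1.3), and let $\Phi\in C^{1+\alpha}(\mathbb R^n,L^2(\Omega))$. Then, for every $T$, system (1.1) has a unique classical solution such that $u$ and $\nabla u$ are bounded. Its first component is the decoupling field of Theorem 4.6.*

*Proof.* Let $u$ be the decoupling field, with Lipschitz constant $L$. Put $(\tilde\sigma,\tilde\rho)(t,x)=(\sigma,\rho)(t,x,u(t,x))$ and
$$
G(t,x,z,q)=f(t,x,u,z,\pi q)+(\pi q)\,\tilde\rho^+\,b(t,x,u,z,\pi q),
$$
where $u=u(t,x)$ and $\pi$ projects onto the ball of radius $\Lambda L$. These data satisfy the hypotheses of Lemma 5.1.

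Take a $u$-solution from $(t,x)$. By Lemma 2.1, $\pi Q=Q$, so $b$ is bounded along it. Remove the drift of $X$ by Girsanov's theorem. Then $Y$ solves the BSDE with generator $G$ along the driftless process. Uniqueness for Lipschitz BSDEs gives $u(t,x)=\bar Y_t^{t,x}$.

By Lemma 5.1, $u=w$. Since $|\nabla u\,\tilde\rho|\le\Lambda L$, equation (5.1) is then (1.1) with $v=\psi$. Lemma 5.2 gives the Hölder regularity, and by continuity the equation extends from a.e. $x$ to every $x$. The bounds on $u$ and $\nabla u$ give $u\in C^\alpha(\mathbb R^n,\mathscr S^2)$.

Conversely, let $(u',v')$ be a classical solution with $u'$ and $\nabla u'$ bounded. Form (5.1) from $u'$ in the same way. Then $(u',v')$ is its strong solution. Lemma 5.1 and continuity in $x$ give $u'(t,x)=\bar Y_t^{t,x}$ for all $(t,x)$, and hence $\bar Y_s=u'(s,\bar X_s)$.

By Lemma 2.1 the projection is inactive. Reversing the Girsanov transformation produces a solution of (1.2) on another basis. Theorem 4.6 gives $u'=u$. Comparing martingale parts gives $v'=v$. ∎

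**Remark 5.1.** The noise $B$ places no restriction on (1.1). Suppose $a$ and $\sigma$ are bounded and Lipschitz, and $2a-\sigma\sigma^*$ is uniformly positive. Take
$$
\rho=(2a-\sigma\sigma^*)^{1/2},\qquad b=0,\qquad f=H(t,x,y,q\rho^{-1},z-q\rho^{-1}\sigma).
$$
Theorem 5.3 then covers every $H$ which is uniformly Lipschitz and bounded at $(y,p,v)=0$. Apart from the boundedness and Lipschitz continuity of the data, this extends the semi-linear theory of [27, Section 5] to systems whose random leading coefficients depend on the solution.
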